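# The Cartan determinant conjecture in characteristic two, and for corners of algebras of global dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cartan determinant conjecture for all finite-dimensional algebras over an algebraically closed field of characteristic two, with no restriction on representation type. We also prove it, over any commutative Artin ring, for all algebras $e\Gamma e$ with $\operatorname{gldim}\Gamma\le2$. This class contains all torsionless-finite Artin algebras, and in particular all representation-finite ones.

## 1. Introduction

If an Artin algebra $A$ has finite global dimension, its Cartan matrix satisfies $\det C_A=\pm1$ [Ei]. The Cartan determinant conjecture asserts that $\det C_A=1$. Classical cases include algebras of global dimension at most two (Zacharia [Za]), positively graded algebras (Wilson [Wi]) and quasi-hereditary algebras (Burgess–Fuller [BF]).

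The most recent results are the following.

- Enomoto [En] proved the conjecture for representation-finite algebras $\Lambda$ over an algebraically closed field. He also proved it for $\operatorname{End}_\Lambda(N)$, provided that $\operatorname{gldim}\Lambda<\infty$ or the characteristic is not two.
- Chen and Guo [CG] proved it for all representation-finite Artin algebras.
- Liu, Shen and Zhang [LSZ] asked the analogous question for smooth finite-dimensional dg algebras, and proved a geometric analogue for many projective varieties.

To my knowledge, the conjecture has not been known in full over any algebraically closed field. Our first theorem removes all hypotheses on representation type in characteristic two.

**Theorem A.** *Let $k$ be a field of characteristic $2$, and let $A$ be a finite-dimensional $k$-algebra whose simple modules have endomorphism ring $k$. If $\operatorname{gldim}A<\infty$, then $\det C_A=1$.*

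The condition on simple modules is automatic if $k$ is algebraically closed or $A$ is a bound quiver algebra. We also answer the dg question of [LSZ] in characteristic two (Corollary 5.2).

Our second theorem holds in every characteristic.

**Theorem B.** *Let $\Gamma$ be an Artin algebra with $\operatorname{gldim}\Gamma\le2$, and let $e\in\Gamma$ be an idempotent. If $\operatorname{gldim}e\Gamma e<\infty$, then $\det C_{e\Gamma e}=1$.*

Recall that $A$ is *torsionless-finite* if only finitely many indecomposable modules embed in finitely generated projective modules.

**Corollary C.** *The conjecture holds for every torsionless-finite Artin algebra. It also holds for the endomorphism algebra of any finitely generated module over any representation-finite Artin algebra.*

This strictly extends the main theorems of [CG] and [En]. For example, an algebra is torsionless-finite whenever all its proper factor algebras are representation-finite; see [Ri] for this and other classes.

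Theorem B uses only Zacharia's theorem. Theorem A uses the cobordism hypothesis in dimension two, due to Hopkins and Lurie, which we cite in the form stated in §4. Its published account [Lu] is a detailed outline; see also [GP]. The proof of Theorem A detects the sign of the determinant by the Hopf map $\eta$, so it gives no information in other characteristics.

The torus invariant used below is the secondary Chern character of Toën–Vezzosi [TV], whose modular symmetry was studied by Ben-Zvi–Nadler [BN]. The computation in §3 is in the spirit of those of Rognes [Ro] and Veen [Ve]. The cocycle in §5 is modelled on Manin's modular symbols.

## 2. Proof of Theorem B

Consider Hom-finite Krull–Schmidt categories $\mathcal X$ over a commutative Artin ring, with finitely many indecomposables. Put
$$d(\mathcal X)=\det\bigl(\operatorname{length}_{\operatorname{End}X}\mathcal X(X,Y)\bigr)_{X,Y\in\operatorname{ind}\mathcal X},\qquad d(0)=1.$$
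Such a category is equivalent to $\operatorname{proj}\Lambda$ for an Artin algebra $\Lambda$, and $d(\mathcal X)=\det C_\Lambda$. It has kernels if and only if $\operatorname{gldim}\Lambda\le2$. Zacharia's theorem [Za] therefore says:
$$\text{if $\mathcal X$ has kernels, then } d(\mathcal X)=1.\tag{1}$$

Now let $\mathcal X=\operatorname{proj}\Gamma$ and $\mathcal P=\operatorname{add}\Gamma e\simeq\operatorname{proj}e\Gamma e$. Call $X\to Y$ a *cover* if $eX\to eY$ is onto. Equivalently, every map from an object of $\mathcal P$ to $Y$ lifts to $X$.

Every $X$ has a cover by an object of $\mathcal P$. Its kernel $\Omega X\in\mathcal X$ is unique up to summands in $\mathcal P$, by Schanuel's argument. Set
$$\mathcal X_j=\{X:\Omega^jX\in\mathcal P\}.$$
These subcategories increase with $j$ and are closed under sums and summands, and $\mathcal X_0=\mathcal P$.

**Lemma 2.1.**

(a) $\mathcal X_j=\mathcal X$ for large $j$.

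(b) If $f:X\to Y$ is a cover with $X\in\mathcal X_j$ and $Y\in\mathcal X_{j+1}$, then $\ker f\in\mathcal X_j$.

*Proof.* (a) Let $g=\operatorname{gldim}e\Gamma e$ and $Y=\Omega^gX$. Then $eY$ is a $g$-th syzygy of $eX$, hence projective. The cover $\Gamma e\otimes_{e\Gamma e}eY\to Y$ has source in $\mathcal P$, and its kernel $N$ satisfies $eN=0$. Thus $0\to N$ is a cover, and $X\in\mathcal X_{g+2}$.

(b) For $j=0$ we have $\ker f=\Omega Y\in\mathcal P$. For $j>0$, choose covers $P\to\ker f$ and $P'\to Y$ with $P,P'\in\mathcal P$. Lifting the second to $X$ gives a cover $P\oplus P'\to X$. The induced map $\Omega X\to\Omega Y$ has kernel $\Omega\ker f$. It is a cover, by the snake lemma over $e\Gamma e$. Now apply induction. ∎

Fix $j\ge1$, and let $\mathcal Y_j$ be the quotient of $\mathcal X_j$ by the maps factoring through $\mathcal X_{j-1}$. For $Y\in\mathcal X_j$, choose a right $\mathcal X_{j-1}$-approximation $p:Y'\to Y$. It is a cover, so $Y''=\ker p$ lies in $\mathcal X_{j-1}$. For $U\in\mathcal X_j$ there is an exact sequence
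$$0\to\mathcal X(U,Y'')\to\mathcal X(U,Y')\to\mathcal X(U,Y)\to\mathcal Y_j(U,Y)\to0.$$

In the Cartan matrix of $\mathcal X_j$, replace the column of each indecomposable $Y\notin\mathcal X_{j-1}$ by
$$\operatorname{col}(Y)-\operatorname{col}(Y')+\operatorname{col}(Y'').$$
This preserves the determinant. By the exact sequence, the result is block triangular, and
$$d(\mathcal X_j)=d(\mathcal X_{j-1})\,d(\mathcal Y_j).\tag{2}$$

**Lemma 2.2.** *The category $\mathcal Y_j$ has kernels.*

*Proof.* We use the standard construction of fibres in a stable category [BM]. Given $f:X\to Y$ in $\mathcal X_j$, let
$$N=\ker\bigl((f,p):X\oplus Y'\to Y\bigr).$$
Then $N\in\mathcal X_j$ by Lemma 2.1(b). The projection $q:N\to X$ has kernel $Y''$, and $fq=0$ in $\mathcal Y_j$.

If $g:U\to X$ satisfies $fg=0$ in $\mathcal Y_j$, then $fg$ factors through $p$. So $g$ lifts along $q$. In particular, every map to $X$ from an object of $\mathcal X_{j-1}$ lifts along $q$.

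Suppose that $h:U\to N$ and that $qh=\beta\alpha$ factors through an object of $\mathcal X_{j-1}$. Write $\beta=q\beta'$. Then $h-\beta'\alpha$ factors through $Y''$, so $h=0$ in $\mathcal Y_j$. Thus $q$ is a kernel of $f$ in $\mathcal Y_j$. ∎

By (1), (2) and the two lemmas, $d(\mathcal P)=d(\mathcal X)=1$. This proves Theorem B.

For Corollary C, take $\mathcal X$ to be the category of torsionless modules in the first case, and the category of all finitely generated modules in the second. In both cases $\mathcal X$ has kernels and finitely many indecomposables. Hence the endomorphism algebra of an additive generator has global dimension at most two. The algebra in question is Morita equivalent to a corner of it. ∎

## 3. Detecting the Hopf map on a torus

In this section $k$ is a perfect field of characteristic $2$. We write $\mathbb S$ for the sphere spectrum and $\wedge$ for the smash product. For a space $N$, let $k\otimes N$ be the colimit of the constant diagram with value $k$ in $E_\infty$-ring spectra. Put
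$$T=\mathbb R^2/\mathbb Z^2,\qquad Q=k\otimes S^1=\mathrm{THH}(k),\qquad R=k\otimes T,$$
$$Y=\tau_{\le5}R,\qquad M=\pi_1(Y^{hT}).$$
The group $T\rtimes SL_2(\mathbb Z)$ acts on $T$, hence on $R$. So $SL_2(\mathbb Z)$ acts on $R^{hT}$ and on $M$.

**Proposition 3.1.**

(a) *Matrices congruent to $1$ modulo $2$ act trivially on $M$.*

(b) *The image of $\eta\in\pi_1\mathbb S$ in $M$ is nonzero.*

We use Bökstedt's calculation (see [HM], [AR]). It gives $\pi_*Q=k[\mu]$, where $|\mu|=2$ and $\mu$ is defined over $\mathbb F_2$. For $k=\mathbb F_2$ it also gives
$$\pi_*(k\wedge Q)=\mathbb F_2[\xi_1,\xi_2,\dots][\mu],\qquad|\xi_i|=2^i-1,$$
and the degree-one operator of the circle action sends $\xi_1$ to $\mu$.

*Proof.* **Step 1: the homotopy of $R$.** The ring $k\otimes(S^1\vee S^1)=Q\wedge_kQ$ has homotopy $k[\mu_1,\mu_2]$. The pinch map sends $\mu$ to $\mu_1+\mu_2$, as one sees by projecting to each circle. Hence a loop of homology class $(p,q)$ sends $\mu$ to $p\mu_1+q\mu_2$. In particular, the attaching map of the $2$-cell of $T$ sends $\mu$ to zero.

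Since $R=(Q\wedge_kQ)\wedge_Qk$ and $k=Q/\mu$, we obtain
$$\pi_*R=k[\mu_1,\mu_2]\oplus k[\mu_1,\mu_2]\,x,\qquad|x|=3.$$
All these generators come from the case $k=\mathbb F_2$. Thus $SL_2(\mathbb Z)$ fixes $x$, and matrices congruent to $1$ modulo $2$ act trivially on $\pi_*R$.

The two coordinate circles give $k$-linear derivations $\sigma_1,\sigma_2$ of degree one. They satisfy
$$\sigma_1\mu_1=\sigma_2\mu_2=0,\qquad\sigma_2\mu_1=\sigma_1\mu_2=x.\tag{3}$$
The first equalities hold because $\pi_3Q=0$. For the others, take $k=\mathbb F_2$ and use the map $R=\mathrm{THH}(Q)\to\mathrm{HH}(Q/k)$, which is equivariant for the second circle. As an associative $k$-algebra, $Q$ is free on $\mu$, so Connes' operator is nonzero on $\mu$. Hence $\sigma_2\mu_1=x$, and $\sigma_1\mu_2=x$ by symmetry.

**Step 2: proof of (a).** The spectral sequence
$$H^i(BT;\pi_jY)\Rightarrow\pi_{j-i}Y^{hT},\qquad H^*(BT;\mathbb F_2)=\mathbb F_2[t_1,t_2],$$
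has $d_2=t_1\sigma_1+t_2\sigma_2$. Its only nonzero terms of total degree one are $E_2^{2,3}$ and $E_2^{4,5}$. By (3), the map $d_2:E_2^{0,2}\to E_2^{2,3}$ is bijective. Therefore
$$M=\operatorname{coker}\bigl(d_2:H^2(BT;\pi_4R)\to H^4(BT;\pi_5R)\bigr).$$
This proves (a). It also shows that $M$ is obtained by extension of scalars from the case $k=\mathbb F_2$. For (b) we may therefore assume $k=\mathbb F_2$.

**Step 3: a consequence of $\eta=0$.** Write $(-)^h$ for homotopy fixed points under the *first* circle, and map $Q$ to $R$ by the inclusion of that circle. The second circle gives a natural map $s:\Sigma X\to X$ for every spectrum $X$ with $T$-action. This map induces $\sigma_2$, is equivariant for the first circle, and is zero when the action is trivial.

Since $\pi_*Q$ is even, $\pi_*Q^h$ is even and surjects onto $\pi_*Q$. Hence the unit extends to an equivariant map
$$u:\mathbb S/\eta\to Q,$$
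where $\mathbb S/\eta$ has the trivial action. Put $D=k\wedge Q$. Let $\zeta\in\pi_2D^h$ be the image of the generator of $H_2(\mathbb S/\eta;k)$.

Because $Sq^2$ is nonzero on $\mathbb S/\eta$, the underlying class of $\zeta$ is $\xi_1^2$ or $\xi_1^2+\mu$. Changing $u$ on the top cell by a lift of $\mu$, we arrange that it is $\xi_1^2$.

*Claim: if $\eta$ vanishes in $M$, then $s\zeta=0$ in $\pi_3(k\wedge Y)^h$.*

Indeed, the unit then has a $T$-equivariant extension $u':\mathbb S/\eta\to Y$. The corresponding class $\zeta'$ satisfies $s\zeta'=0$. The extensions $u$ and $u'$ differ by some $w\in\pi_2Y^h$. So $s\zeta$ is the Hurewicz image of $sw$.

Let $w_0\in\pi_2Y$ be the underlying class of $w$. Then $\sigma_1w_0=0$. The Hurewicz image of $\sigma_2w_0$ is $\sigma_2(\xi_1^2)=0$. The underlying spectrum of $Y$ is a $k$-module, so its Hurewicz map is injective, and $\sigma_2w_0=0$. By (3), $w_0=0$.

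Thus $w$ has filtration at least two, with leading term $t_1w_1$, where $w_1\in\pi_4Y$ and $\sigma_1w_1=0$. By (3), $w_1$ is a combination of $\mu_1^2$ and $\mu_2^2$, so $\sigma_2w_1=0$. Hence $sw\in\pi_3Y^h$ has filtration at least four. As $\pi_jY=0$ for $j>5$, we get $sw=0$. This proves the claim.

**Step 4: $s\zeta\ne0$.** Let
$$\bar R=R\wedge_Qk,\qquad\pi_*\bar R=k[\mu_2]\oplus k[\mu_2]\,x.$$
This is a $k$-algebra with an action of the first circle, and there is an equivariant map $k\wedge Y\to\tau_{\le5}\bar R$. We show that $s\zeta$ has nonzero image in $\pi_3(\tau_{\le5}\bar R)^h$.

The algebra $k\wedge R$ is the cyclic bar construction of $D$ over $k$. Therefore
$$\bar R=(k\wedge R)\wedge_Dk=k\wedge_Dk$$
is the bar construction of the augmented algebra $D$. Let $I$ be the augmentation ideal. After splitting off $k$, the bar construction has an equivariant filtration $L_1\to L_2\to\cdots$ with $L_j/L_{j-1}=(\Sigma I)^{\otimes_kj}$. The map $\Sigma I\to\bar R$ induced by $s$ is the inclusion of $L_1$.

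Represent $k$-modules with circle action by mixed complexes $(L,d,\sigma)$, with $L_1\subset L_2$. Homotopy fixed points are computed by $(L[[t]],d+t\sigma)$. The image of $s\zeta$ is represented by a cycle
$$z=z_0+tz_1+\cdots\in L_1[[t]],$$
where $z_0$ represents $[\xi_1^2]$.

The bar differential sends $[\xi_1|\xi_1]$ to $[\xi_1^2]$. So we can choose $v\in L_2$ with $dv=z_0$ whose image in $L_2/L_1$ represents $[\xi_1|\xi_1]$. Then
$$z+(d+t\sigma)v=ty+O(t^2),\qquad y=z_1+\sigma v.$$
Here $y$ is a $d$-cycle of degree five. Since $\sigma\xi_1=\mu$, its image in $L_2/L_1$ represents
$$[\mu|\xi_1]+[\xi_1|\mu].$$

This is the nonzero product $[\mu][\xi_1]$ in
$$\operatorname{Tor}^{\pi_*D}(k,k)=\Lambda\bigl([\mu],[\xi_1],[\xi_2],\dots\bigr).$$
The generators have degrees $3,2,4,8,\dots$, so this exterior algebra has the same Poincaré series as $\pi_*\bar R$. The bar spectral sequence therefore collapses, and $y\ne0$ in $\pi_5\bar R$.

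In the spectral sequence for $(\tau_{\le5}\bar R)^h$, the class $ty$ could only be hit by $d_2$ from $\pi_4\bar R=k\mu_2^2$. But $\sigma_1(\mu_2^2)=0$. So $s\zeta\neq0$, and (b) follows from the claim in Step 3. ∎

## 4. Field theories

Let $\mathfrak B$ be a symmetric monoidal $(\infty,2)$-category, and put $\Omega\mathfrak B=\operatorname{End}(\mathbf 1)$. Let $\mathfrak B^d$ be the $\infty$-category of dualizable objects and of $1$-morphisms $f$ having a right adjoint $f^r$. We use two cited results.

**(I) The cobordism hypothesis** [Lu, Theorem 2.4.18, for a trivial bundle]. Let $\mathrm{Bord}_2(N)$ be the bordism $(\infty,2)$-category of $2$-framed manifolds with a map to a space $N$. Restriction to points identifies symmetric monoidal functors $\mathrm{Bord}_2(N)\to\mathfrak B$ with maps from $N$ to the space of fully dualizable objects of $\mathfrak B$. The same holds for $\mathrm{Bord}_1(N)$ and dualizable objects.

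**(II) Functoriality of traces** [HSS, §2], based on [JS]. For an oriented circle $F$ there is a symmetric monoidal functor
$$\mathrm{Tr}_F:\operatorname{Fun}(F,\mathfrak B^d)\to\Omega\mathfrak B,$$
natural in $\mathfrak B$ and in $F$. Naturality in $F$ includes equivariance under rotations.

On objects, $\mathrm{Tr}_F$ is the value on $F$ of the one-dimensional theory. On morphisms, it is obtained by extending $f$ to an oplax monoidal transformation of theories, whose component at negative points is $f^-=(f^r)^\vee$. So reversing orientations gives
$$\mathrm{Tr}_{\bar F}X=\mathrm{Tr}_F(X^\vee),\qquad\mathrm{Tr}_{\bar F}f=\mathrm{Tr}_F(f^-).$$

Let $X$ be a family of fully dualizable objects on $F$. There are two ways to obtain an equivalence $\mathrm{Tr}_FX\simeq(\mathrm{Tr}_{\bar F}X)^\vee$.

- Evaluation and coevaluation have right adjoints, so $X^\vee$ is dual to $X$ in $\operatorname{Fun}(F,\mathfrak B^d)$. Hence $\mathrm{Tr}_F(\mathrm{ev}_X)$ is a perfect pairing. Call the resulting equivalence $m_X$.
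- Give $F$ the product framing $\varphi=(\text{tangent},\text{normal})$. The dual of $\bar F$ with its product framing is $(F,-\varphi)$. For odd $l$, rotating $\varphi$ through the angle $l\pi$ gives an equivalence $r_l$.

**Lemma 4.1.** *There is an odd integer $l$ such that $m_X\simeq r_l$, naturally in $F$, $X$ and $\mathfrak B$.*

*Proof.* By (I) and (II), it suffices to treat the tautological family in $\mathfrak B=\mathrm{Bord}_2(F)$, naturally in $F$. There the space of equivalences $(F,\varphi)\to(F,-\varphi)$ is the moduli space of annuli with a framing and a map to $F$, both prescribed on the boundary.

The diffeomorphism group of an annulus relative to its boundary is homotopy equivalent to $\mathbb Z$, generated by the Dehn twist. The space of maps to $F$ relative to the boundary is homotopy discrete, and $\mathbb Z$ permutes its components simply transitively. So the moduli space without framings is contractible.

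The space of framings is the space of paths from $1$ to $-1$ in $\operatorname{Map}(F,GL_2^+(\mathbb R))\simeq\mathbb Z\times S^1$. Its components are contractible and are represented by the $r_l$. The moduli space of oriented circles is connected, so the integer $l$ determined by $m_X$ is constant. The identification $m_X\simeq r_l$ is then unique up to contractible choice, hence natural. ∎

For an $E_\infty$-ring $K$, let $\mathfrak B(K)$ be the $(\infty,2)$-category of $K$-algebras, bimodules and bimodule maps. Then $\Omega\mathfrak B(K)=\mathrm{Mod}_K$ and $\Omega^2\mathfrak B(K)=\Omega^\infty K$. Smooth proper algebras are fully dualizable [Lu, §§4.1–4.2].

Each point of a space $N$ gives a map $k\to k\otimes N$. So an object $X\in\mathfrak B(k)$ gives, by base change, a family
$$X_N:N\to\mathfrak B(k\otimes N),$$
naturally in $N$. Put $H_F(X)=\mathrm{Tr}_F(X_F)$.

This is the categorified Chern character of [HSS], that is, topological Hochschild homology with its circle action. It is a symmetric monoidal functor from $\mathfrak B(k)^d$ to $(k\otimes F)$-modules, natural in $F$. Its base change along $k\otimes F\to k$ is $\mathrm{HH}(-/k)$.

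By the additivity theorems of [HSS], $H_F$ sends finite products of algebras to direct sums. It sends a perfect complex, viewed as a $1$-morphism $k\to k$, to multiplication by its Euler characteristic. Both statements hold equivariantly under rotations.

## 5. Proof of Theorem A

**Theorem 5.1.** *Let $A$ be a smooth proper dg algebra over a perfect field $k$ of characteristic $2$. Let $P_1,\dots,P_n$ be perfect modules whose Chern characters form a basis of $\mathrm{HH}_*(A/k)$. If the Euler matrix $C=(\chi(P_i,P_j))$ lies in $GL_n(\mathbb Z)$, then $\det C=1$.*

*Proof.* Replacing $A$ by $A\times k^3$, we may assume $n\ge3$. Let $S=k^n$, and let $f:S\to A$ be the $1$-morphism given by the $P_i$.

The map $H_F(f)$ is a map of perfect modules over the connective ring $k\otimes F$. By hypothesis, it becomes an equivalence after base change to $\pi_0(k\otimes F)=k$. By Nakayama's lemma,
$$H_F(f):H_F(S)\xrightarrow{\ \sim\ }H_F(A).\tag{4}$$
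The composite $f^rf$ is the matrix of complexes $\operatorname{RHom}(P_i,P_j)$. Hence
$$H_F(f^rf)=C\quad\text{on}\quad H_F(S)=(k\otimes F)^n.\tag{5}$$
Both (4) and (5) are natural in $F$.

**Step 1: the torus invariant.** Keep the notation of §3 and put $E=R^{hT}$. Let $\mathrm{Fr}$ be the space of positively oriented bases $(v_1,v_2)$ of $\mathbb R^2$, regarded as constant framings of $T$.

For $X\in\{S,A\}$, apply (I) to the family $X_T$. Evaluate the resulting theory on $T$, with a constant framing and the identity map to $T$. By naturality this gives a $T\rtimes SL_2(\mathbb Z)$-equivariant map $\mathrm{Fr}\to\Omega^\infty R$. Translations act trivially on $\mathrm{Fr}$, so we obtain an $SL_2(\mathbb Z)$-equivariant map
$$Z_X:\mathrm{Fr}\to\Omega^\infty E.$$

For a primitive vector $a\in\mathbb Z^2$, let $\mathrm{Fr}_a$ be the contractible subspace where $v_1\in\mathbb R_{>0}a$. The circles parallel to $a$ are the fibres $F_b$ of a bundle $T\to B$ over a circle. Orient the fibres by $v_1$ and the base by $v_2$. Define a local system of dualizable $R$-modules on $B$ by
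$$V_X(b)=H_{F_b}(X)\wedge_{k\otimes F_b}R.$$

Pulling back the bundle defines a symmetric monoidal functor $\mathrm{Bord}_1(B)\to\Omega\mathrm{Bord}_2(T)$. Its composite with our theory is the one-dimensional theory of $V_X$. Writing $\operatorname{tr}_B$ for the value of such a theory on $B$, we have
$$Z_X|_{\mathrm{Fr}_a}\simeq\operatorname{tr}_BV_X.\tag{6}$$

Now (4) gives a homotopy
$$\gamma_a:Z_S|_{\mathrm{Fr}_a}\simeq Z_A|_{\mathrm{Fr}_a}.$$
Both (4) and (6) are natural for isomorphisms of the oriented bundles. Thus $\gamma_a$ is equivariant under translations, and so is a homotopy in $\Omega^\infty E$. For the same reason, the $\gamma_a$ together form an $SL_2(\mathbb Z)$-equivariant homotopy on $\coprod_a\mathrm{Fr}_a$.

For a path $\omega$ in $\mathrm{Fr}$ from $\mathrm{Fr}_a$ to $\mathrm{Fr}_{a'}$, consider the loop
$$\gamma_a\cdot Z_A(\omega)\cdot\gamma_{a'}^{-1}\cdot Z_S(\omega)^{-1}.$$
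Translate it to the base point $0$, and let $c(\omega)$ be its image under $\pi_1E\to M$. Then $c$ is additive under concatenation, and
$$c(g\omega)=g\,c(\omega)\qquad(g\in SL_2(\mathbb Z)).$$
It depends only on the homotopy class of the path traced by the direction of $v_1$.

**Step 2: $c$ vanishes on a half-turn.** For non-opposite primitive vectors $a,a'$, write $c(a,a')$ for the value on the shorter arc from $a$ to $a'$. By Proposition 3.1(a),
$$c(ga,ga')=c(a,a')\qquad\text{whenever }g\equiv1\pmod2.$$

The matrix $\begin{pmatrix}1&0\\2&1\end{pmatrix}$ fixes $(0,1)$ and sends $(1,-1)$ to $(1,1)$. Hence $c((1,-1),(0,1))=c((1,1),(0,1))$, and so
$$c((1,-1),(1,1))=0.$$

The matrix $\begin{pmatrix}1&-2\\0&1\end{pmatrix}$ fixes $(1,0)$ and sends $(1,1)$ to $(-1,1)$. In the same way,
$$c((1,1),(-1,1))=0.$$

Put $a=(1,-1)$. Adding these equalities shows that $c$ vanishes on the positive half-turn from $a$ to $-a$. Applying $-1\in SL_2(\mathbb Z)$, it also vanishes on the positive half-turn from $-a$ to $a$. Let $\omega$ rotate a framing in $\mathrm{Fr}_a$ through the angle $l\pi$ of Lemma 4.1. Then
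$$c(\omega)=0.\tag{7}$$

**Step 3: $c(\omega)$ in terms of $C$.** Put $W_X(b)=H_{\bar F_b}(X)\wedge_{k\otimes F_b}R$. For the vector $-a$, formula (6) reads
$$Z_X|_{\mathrm{Fr}_{-a}}\simeq\operatorname{tr}_{\bar B}W_X=\operatorname{tr}_B(W_X^\vee).$$
The path $\omega$ rotates the framing of every fibre. So $Z_X(\omega)$ is obtained by applying $\operatorname{tr}_B$ to $r_l:V_X\simeq W_X^\vee$. By Lemma 4.1 we may replace $r_l$ by $m_X$, equivariantly under $T$.

The loop defining $c(\omega)$ is therefore $\operatorname{tr}_B$ of the automorphism of $V_S$ given on each fibre by
$$m_S^{-1}\circ H_{\bar F}(f)^\vee\circ m_A\circ H_F(f).$$
In $\mathfrak B(k)$ we have
$$\mathrm{ev}_A\circ(f\otimes f^-)\simeq\mathrm{ev}_S\circ(f^rf\otimes1).$$
Applying $H_F$ identifies our automorphism with $H_F(f^rf)$, naturally in $F$. By (5), it is the integer matrix $C$ acting on the constant local system $R\wedge\mathbb S^n$.

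Thus $c(\omega)$ is the image in $M$ of $\delta(C)$, where
$$\delta:GL_n(\mathbb Z)=\pi_1B\!\operatorname{Aut}(\mathbb S^n)\longrightarrow\pi_1(\mathbb S^{hT})$$
is the homomorphism induced by $\operatorname{tr}_B$ on constant local systems of spectra.

**Step 4: the sign.** To compute $\delta$ on permutation matrices, use the symmetric monoidal functor from finite sets and spans to spectra. In the category of spans, the trace of the constant family with value $J$ is the finite set $J$, naturally in bijections.

Finite sets form a $1$-groupoid and $BT$ is simply connected. So the $T$-equivariant structure on this trace is the trivial one. Therefore $\delta$ restricts to the homomorphism induced by
$$B\Sigma_n\to\Omega^\infty\mathbb S\to\Omega^\infty\mathbb S^{hT}.$$
By the Barratt–Priddy–Quillen theorem, this sends a transposition to $\eta$.

Since $n\ge3$, the group $SL_n(\mathbb Z)$ is perfect, so $\delta$ factors through the determinant. If $\det C=-1$, then $c(\omega)$ is the image of $\eta$ in $M$. This is nonzero by Proposition 3.1(b), contradicting (7). Hence $\det C=1$. ∎

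**Proof of Theorem A.** The simple modules are absolutely simple. So extending scalars to $\bar k$ preserves the Cartan matrix and the global dimension. We may therefore assume that $k$ is algebraically closed and, by Morita invariance, that $A$ is basic. Then $A$ is smooth and proper.

Keller's theorem [Ke, 2.5] states that, for such an algebra of finite global dimension, the inclusion $ke_1\times\dots\times ke_n\subset A$ of a complete set of primitive orthogonal idempotents induces an isomorphism on cyclic homology, and hence on Hochschild homology. So the Chern characters of the $P_i=e_iA$ form a basis of $\mathrm{HH}_*(A/k)$. Their Euler matrix is $C_A$ up to transposition, and it is unimodular [Ei]. Theorem 5.1 applies. ∎

**Corollary 5.2.** *Let $A$ be a smooth finite-dimensional dg algebra over an algebraically closed field $k$ of characteristic $2$. Then the Euler form on $K_0(A)$ has determinant $1$.*

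This answers [LSZ, Question 1.3] in characteristic two.

*Proof.* By [Or, Corollary 2.20], $\operatorname{Perf}A$ is an admissible subcategory of a proper dg category $\mathcal D$ with a full exceptional collection. The group $K_0(\mathcal D)$ is free of finite rank with unimodular Euler form, and $K_0(\mathcal D)\otimes k\cong\mathrm{HH}_*(\mathcal D)$. These properties pass to semiorthogonal summands. Apply Theorem 5.1 to modules representing a basis of $K_0(A)$. ∎

## References

[AR] V. Angeltveit, J. Rognes, *Hopf algebra structure on topological Hochschild homology*, Algebr. Geom. Topol. 5 (2005).

[BF] W. D. Burgess, K. R. Fuller, *On quasihereditary rings*, Proc. Amer. Math. Soc. 106 (1989).

[BM] A. Beligiannis, N. Marmaridis, *Left triangulated categories arising from contravariantly finite subcategories*, Comm. Algebra 22 (1994).

[BN] D. Ben-Zvi, D. Nadler, *Secondary traces*, arXiv:1305.7177.

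[CG] L. Chen, Q. Guo, *The Cartan determinant conjecture for representation-finite Artin algebras*, arXiv:2610.14638.

[Ei] S. Eilenberg, *Algebras of cohomologically finite dimension*, Comment. Math. Helv. 28 (1954).

[En] H. Enomoto, *The Cartan determinant conjecture for representation-finite algebras*, arXiv:2608.23132.

[GP] D. Grady, D. Pavlov, *The geometric cobordism hypothesis*, arXiv:2111.01095.

[HM] L. Hesselholt, I. Madsen, *On the K-theory of finite algebras over Witt vectors of perfect fields*, Topology 36 (1997).

[HSS] M. Hoyois, S. Scherotzke, N. Sibilla, *Higher traces, noncommutative motives, and the categorified Chern character*, Adv. Math. 309 (2017).

[JS] T. Johnson-Freyd, C. Scheimbauer, *(Op)lax natural transformations, twisted quantum field theories, and "even higher" Morita categories*, Adv. Math. 307 (2017).

[Ke] B. Keller, *Invariance and localization for cyclic homology of DG algebras*, J. Pure Appl. Algebra 123 (1998).

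[LSZ] Y. Liu, Y. Shen, Z. Zhang, *Cartan determinants in algebraic geometry*, arXiv:2609.29598.

[Lu] J. Lurie, *On the classification of topological field theories*, Current Developments in Mathematics 2008 (2009), 129–280.

[Or] D. Orlov, *Finite-dimensional differential graded algebras and their geometric realizations*, Adv. Math. 366 (2020).

[Ri] C. M. Ringel, *On the representation dimension of artin algebras*, Bull. Inst. Math. Acad. Sin. 7 (2012).

[Ro] J. Rognes, *Trace maps from algebraic K-theory to the integers (after Marcel Bökstedt)*, J. Pure Appl. Algebra 125 (1998).

[TV] B. Toën, G. Vezzosi, *Caractères de Chern, traces équivariantes et géométrie algébrique dérivée*, Selecta Math. 21 (2015).

[Ve] T. Veen, *Detecting periodic elements in higher topological Hochschild homology*, Geom. Topol. 22 (2018).

[Wi] G. V. Wilson, *The Cartan map on categories of graded modules*, J. Algebra 85 (1983).

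[Za] D. Zacharia, *On the Cartan matrix of an Artin algebra of global dimension two*, J. Algebra 82 (1983).
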